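# Primal-Dual Algorithms for Belief Propagation Fixed Points: a Complexity Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of computing a fixed point of belief propagation (BP) on a factor graph with cycles, where BP itself need not converge. The best general guarantee we know, due to Shin, covers binary pairwise models with bounded potentials and needs $2^{O(\Delta)}n^2\epsilon^{-4}\log^3(n/\epsilon)$ iterations on $n$ variables of maximum degree $\Delta$. We develop a primal-dual message-passing method whose multipliers are controlled by a smooth last block, as in nonconvex ADMM. On the same models it needs $O(\Delta^4 n\epsilon^{-2})$ single-node updates, under any schedule. With a slack block on every edge, it finds messages with residual at most $\epsilon$ on every factor graph, in time polynomial in the input size and $1/\epsilon$. Degrees, alphabets and weights are arbitrary, and hard constraints are allowed. Finally, we show that the problem is CLS-complete when $\epsilon$ is written in binary, even for bounded-degree Ising models with bounded couplings.

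## 1 Introduction

Belief propagation is a standard tool for inference in coding theory, statistical physics and machine learning. As a concrete instance, take an Ising model with spins $\sigma_i=\pm1$ and distribution proportional to $\prod_i e^{b_i\sigma_i}\prod_{ij}(1+J_{ij}\sigma_i\sigma_j)$. BP looks for a solution of

$$w_{j\to i}=\operatorname{artanh}\Big(J_{ij}\tanh\big(b_j+\textstyle\sum_{k\sim j,\,k\ne i}w_{k\to j}\big)\Big).$$

A solution exists by Brouwer's theorem, but iterating the equations may oscillate forever. Can an approximate solution be found in polynomial time by other means? Shin [17] showed that it can for binary pairwise models with bounded potentials and degree $O(\log n)$. To our knowledge, the question has remained open for general models, including Ising models of larger degree.

We answer it for the general model

$$\mathbb P(x)\propto\prod_f\psi_f(x_{\partial f}),\qquad x\in[q]^n, \tag{1}$$

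where each factor $\psi_f$ is a nonnegative table that is not identically zero. We write $N$ for the number of variable–factor incidences and $\Delta$ for the maximum degree of the factor graph.

Our method comes from the analysis of nonconvex ADMM by Zhang, Ma and Zhang [23], which builds on [11]. There, a smooth last block makes the multiplier essentially a gradient. Dual increments are then bounded by primal increments, and a corrected Lagrangian decreases. When no such block exists, a slack block is added at the price of an $O(\epsilon)$ perturbation. We carry out both steps for the Bethe free energy, with a noisy channel as the slack.

### 1.1 Related literature

Interior BP fixed points are the stationary points of the Bethe free energy [21]. BP converges under weak-interaction conditions [15], and on ferromagnetic Ising models from a suitable start [12]. The optimal Bethe value of attractive binary models can be approximated in polynomial time [19].

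For general models, convergent alternatives include belief optimization [20], propagation and scaling [18], and double-loop methods [10, 22]; see [16] for continuous models. These works give no polynomial bound for reaching a small message residual. Such bounds were obtained for independent sets by Chandrasekaran et al. [3], and then by Shin [17], whose bound is $2^{O(\Delta)}n^2\epsilon^{-4}\log^3(n/\epsilon)$ iterations.

Two obstacles prevent a direct use of optimization theory. First, results for linearly constrained nonconvex problems [11, 14, 23, 24] require Lipschitz gradients or weak convexity, and the Bethe free energy in general has neither. Second, beliefs can be exponentially small in $\Delta$. A large message residual may therefore produce an exponentially small decrease in free energy.

Several of our ingredients are known. Eliminating edge beliefs and using matrix scaling go back to [18, 20]. Our node update is a Bregman proximal step [2]. Birkhoff's theorem was applied to matrix scaling in [9] and to the stability of the scalings in [13]. Our reduction starts from the theorem of Fearnley, Goldberg, Hollender and Savani [7], and borrows their use of squared penalties to encode a computation.

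### 1.2 Our contributions

(i) For positive pairwise models whose pair factors have max/min ratio at most $W$, we reach relative residual $\epsilon$ in $O(W^6\Delta^3N\epsilon^{-2}\log W)$ node updates. Compared with [17], the dependence on the degree becomes polynomial, the dependence on the size becomes linear, and $\epsilon^{-4}$ becomes $\epsilon^{-2}$. The result extends to higher-order factors (Theorem 4.1).

(ii) For every model (1), we give a fully polynomial-time scheme for reaching residual $\epsilon$ in total variation. The bound on the number of updates does not depend on the values of the factors (Theorem 4.2).

(iii) We prove that the problem is CLS-complete when $\epsilon$ is given in binary (Theorem 5.1). Thus $\mathrm{poly}(1/\epsilon)$ cannot be replaced by $\mathrm{polylog}(1/\epsilon)$ in (i) or (ii), unless every problem in CLS is solvable in polynomial time.

### 1.3 Organization of the paper

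Section 2 defines approximate fixed points and the basic model. Section 3 presents the algorithm and its complexity. Section 4 extends the result to all factor graphs, and Section 5 proves completeness. The technical lemmas are proved in the appendix.

## 2 Fixed Points over Factor Graphs

Let $m$ be a collection of positive probability vectors $m_{i\to f}$ and $m_{f\to i}$ on $[q]$. The BP map returns the probability vectors

$$\mathrm{BP}(m)_{i\to f}(s)\propto\prod_{f'\ni i,\,f'\ne f}m_{f'\to i}(s),\qquad \mathrm{BP}(m)_{f\to i}(s)\propto\sum_{x_{\partial f}:\,x_i=s}\psi_f(x_{\partial f})\prod_{j\in\partial f\setminus i}m_{j\to f}(x_j). \tag{2}$$

Products, roots, exponentials and logarithms of vectors are taken entrywise. We write $\operatorname{osc}(z)=\max_s z(s)-\min_s z(s)$.

**Definition 2.1 ($\epsilon$-fixed point).** Let $\epsilon\in(0,1]$. We call $m$ an *$\epsilon$-fixed point* if every message $m_e$ is within total variation distance $\epsilon$ of $\mathrm{BP}(m)_e$. We call it a *relative $\epsilon$-fixed point* if $\operatorname{osc}(\log m_e-\log\mathrm{BP}(m)_e)\le\epsilon$ for every message.

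In the relative case all ratios $m_e(s)/\mathrm{BP}(m)_e(s)$ lie in $[e^{-\epsilon},e^{\epsilon}]$, so $m$ is also an $\epsilon$-fixed point. The criterion in [17] is of this multiplicative kind. Both notions measure a residual, not the distance to an exact fixed point.

We shall use the Hellinger distance $H(u,u')=\|\sqrt u-\sqrt{u'}\|_2$. It does not increase under marginalization, and

$$\|u-u'\|_1\le2H(u,u'),\qquad|\langle z,u-u'\rangle|\le\operatorname{osc}(z)\,H(u,u'). \tag{3}$$

### 2.1 The basic model and the $\epsilon$-stationary solution

Our basic model is a normal graph in the sense of Forney [8], with a kernel on each edge. Let $E$ be the edge set. Each edge consists of two half-edges $h$ and $\bar h$, and each half-edge carries a variable $x_h\in[q]$. A node $a$ has a set $\partial a$ of at most $\Delta$ half-edges and a nonzero function $\psi_a\ge0$ of their variables. The edge $\{h,\bar h\}$ contributes the weight $K_h(x_h,x_{\bar h})$, where $K_{\bar h}=K_h^\top$.

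**Assumption 2.2.** All entries of all kernels $K_h$ lie in $[1/W,1]$, where $W\ge2$.

Given incoming log-messages $y_h\in\mathbb R^q$, the belief at node $a$ is

$$p_a(x)\propto\psi_a(x)\exp\Big(\sum_{h\in\partial a}y_h(x_h)\Big).$$

Let $u_h$ be its marginal on $x_h$. The message leaving $a$ through $h$ is proportional to $u_he^{-y_h}$. The BP update of $y_h$ is therefore, up to an additive constant,

$$\Phi_h(y)=\log K_h\big(u_{\bar h}e^{-y_{\bar h}}\big).$$

**Definition 2.3 ($\epsilon$-stationary solution).** We call $y$ *$\epsilon$-stationary* if $\operatorname{osc}(y_h-\Phi_h(y))\le\epsilon$ for all $h$.

### 2.2 The last block and its multiplier

**Proposition 2.4 (Birkhoff [1]; see [9]).** Let $K$ have entries in $[1/W,1]$, and let $v$ be a probability vector. For all $\beta,\beta'\in\mathbb R^q$,

$$\operatorname{osc}\big(\log K(ve^{-\beta})-\log K(ve^{-\beta'})\big)\le\kappa\operatorname{osc}(\beta-\beta'),\qquad\kappa=\frac{W-1}{W+1}\le1-\frac1W.$$

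Zero entries of $v$ are handled by deleting the corresponding columns of $K$.

For probability vectors $u,v$, consider the scaling equations

$$\alpha=\log K(ve^{-\beta}),\qquad\beta=\log K^\top(ue^{-\alpha}). \tag{4}$$

By Proposition 2.4, they have a unique solution modulo constants. Shift $\alpha$ so that the first equation holds exactly. Computing $\sum_{s,t}u(s)v(t)K(s,t)e^{-\alpha(s)-\beta(t)}$ in both orders shows that the second then holds exactly too. Moreover, $\operatorname{osc}(\alpha),\operatorname{osc}(\beta)\le\log W$.

Define

$$G(u,v)=\max_{\alpha,\beta}\Big\{-\langle\alpha,u\rangle-\langle\beta,v\rangle-\log\sum_{s,t}u(s)v(t)K(s,t)e^{-\alpha(s)-\beta(t)}\Big\}. \tag{5}$$

The objective is concave, and its gradient vanishes at a solution of (4). Hence $G(u,v)=-\langle\alpha,u\rangle-\langle\beta,v\rangle$ for such a solution.

Put $f_a(p)=\sum_xp(x)\log(p(x)/\psi_a(x))$. With the edge beliefs minimized out, the Bethe problem is the multi-block program

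$$\min\ F=\sum_af_a(p_a)+\sum_{e=\{h,\bar h\}}G_e(u_h,u_{\bar h})\quad\text{s.t.}\quad A_hp_a-u_h=0\quad(h\in\partial a), \tag{6}$$

where $A_h$ is marginalization. The last block $u$ enters the constraints through the identity.

We write $(\lambda_h,\lambda_{\bar h})$ for the solution of (4) with data $(K_h,u_h,u_{\bar h})$. It plays the role of the multiplier $-\nabla G_e$. From now on $p$, $u$, $\lambda$ and $F$ are functions of $y$.

## 3 Proximal Primal-Dual Message Passing

Set

$$L=12W^2,\qquad\eta=\frac1{L\Delta},\qquad\delta=\frac{\eta\epsilon}{6\Delta}. \tag{7}$$

The algorithm maintains approximate multipliers satisfying

$$\operatorname{osc}(\tilde\lambda_h-\lambda_h)\le\delta\quad\text{for all }h. \tag{8}$$

A node $a$ is *active* if $\operatorname{osc}(y_h-\tilde\lambda_h)>\epsilon/3$ for some $h\in\partial a$.

> **Algorithm 1: Proximal primal-dual message passing**
>
> Start from $y=0$ and compute $\tilde\lambda$ satisfying (8). While some node is active:
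>
> **[Step 1]** Choose any nonempty set $S$ of active nodes. For all $a\in S$ and $h\in\partial a$, set $y_h\leftarrow(1-\eta)y_h+\eta\tilde\lambda_h$.
>
> **[Step 2]** Recompute the marginals $u_h$ at the nodes of $S$.
>
> **[Step 3]** On each edge that meets $S$, iterate (4) to restore (8).

Step 1 replaces $p_a$ by the exact minimizer of

$$f_a(p)-\sum_{h\in\partial a}\langle\tilde\lambda_h,A_hp\rangle+(1/\eta-1)\,\mathrm{KL}(p\,\|\,p_a).$$

The freedom in $S$ covers both Gauss–Seidel and Jacobi updating. An iteration counts as $|S|$ *node updates*.

One node update costs one ordinary BP update at that node and at most $\Delta$ scalings. By Proposition 2.4, each scaling needs $O(W\log(W\Delta/\epsilon))$ products with a $q\times q$ matrix. Only the updated node and its neighbors can change their active status.

The analysis rests on three lemmas. The first bounds dual increments by primal increments, uniformly up to the boundary of the simplex.

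**Lemma 3.1.** Let $(\alpha,\beta)$ and $(\alpha',\beta')$ solve (4) for $(u,v)$ and $(u',v')$, and let $d=\max\{H(u,u'),H(v,v')\}$. Then

$$\max\{\operatorname{osc}(\alpha'-\alpha),\operatorname{osc}(\beta'-\beta)\}\le5W^2d, \tag{9}$$

$$G(u',v')\le G(u,v)-\langle\alpha,u'-u\rangle-\langle\beta,v'-v\rangle+Ld^2. \tag{10}$$

We define the potential function

$$\Psi(y)=F(y)+\frac\delta L\sum_h\rho_h(y),\qquad\rho_h=\operatorname{osc}(y_h-\lambda_h).$$

The second term is what removes the exponential dependence on the degree. If an update moves the beliefs, then $F$ decreases. If it barely moves them, then by (9) the multipliers barely move, and the residuals $\rho_h$ at the updated node contract.

**Lemma 3.2.** Each iteration of Algorithm 1 decreases $\Psi$ by at least $|S|\,\epsilon^2/(108L^3\Delta^3)$.

**Lemma 3.3.** For every $y$, we have $\Psi(0)-\Psi(y)\le2|E|\log W$.

We can now state the complexity of the algorithm.

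**Theorem 3.4.** Under Assumption 2.2, for any choice of the sets $S$, Algorithm 1 stops after at most

$$216\,L^3\Delta^3|E|\,\epsilon^{-2}\log W=O\big(W^6\Delta^3|E|\,\epsilon^{-2}\log W\big)$$

node updates. Its output is $\epsilon$-stationary.

*Proof.* The count follows from Lemmas 3.2 and 3.3. At termination, $\rho_h\le\epsilon/3+\delta\le\epsilon/2$ for all $h$. Since $\lambda_h=\log K_h(u_{\bar h}e^{-\lambda_{\bar h}})$, Proposition 2.4 gives

$$\operatorname{osc}(y_h-\Phi_h(y))\le\rho_h+\operatorname{osc}(\lambda_h-\Phi_h(y))\le\rho_h+\kappa\rho_{\bar h}\le\epsilon.\qquad\square$$

**Remark 3.5 (finite precision).** Additive constants do not matter, so $\tilde\lambda$ and $y$ can be kept in the box $[-\lceil\log W\rceil,0]$. Compute $\tilde\lambda$ to accuracy $\delta/2$, and round $y$ to a grid of mesh at most $\eta\delta/4$. The rounding amounts to a further error of at most $\delta/2$ in (8), so the analysis is unchanged.

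By (9) and Proposition 2.4, errors in the marginals and in the scaling iterations are amplified by at most a polynomial in $W$. Each BP update is $\Delta$-Lipschitz in the log-messages, so the output can also be rounded to rationals after halving $\epsilon$. The bit complexity is therefore polynomial in the input size, $W$ and $1/\epsilon$.

## 4 Extending the Basic Model

In (1), the copies of a variable seen by different factors must agree exactly. This corresponds to identity kernels, which violate Assumption 2.2. We give two remedies, both based on the channel

$$K_\tau=(1-\tau)I+\tau\Pi,\qquad\Pi=\tfrac1q\mathbf 1\mathbf 1^\top,$$

whose entries lie in $[\tau/q,1]$.

### 4.1 Positive factors

A positive factor already contains enough noise, and no perturbation is needed.

**Theorem 4.1.** Suppose that all factors in (1) are positive, and that $\max\psi_f/\min\psi_f\le W$ for every factor of arity at least two, where $W\ge2$.

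(a) If all arities are at most two, a relative $\epsilon$-fixed point is found after $O(W^6\Delta^3N\epsilon^{-2}\log W)$ node updates.

(b) If all arities are at most $r$, the same bound holds with $W$ replaced by $8qrW$ and $\epsilon$ by $\epsilon/r$.

*Proof.* Create a node for each variable. Its function vanishes unless all its arguments agree, and then equals the product of the unary factors of that variable. For unary $f$, put $m_{f\to i}\propto\psi_f$. For other $f$, put $m_{f\to i}\propto e^{y_h}$, where $h$ is the half-edge at $i$ leading toward $f$. Define all $m_{i\to f}$ by (2), so that their residuals vanish.

(a) Use each pair factor, divided by its maximum, as a kernel. Then $\Phi_h(y)=\log\mathrm{BP}(m)_{f\to i}$ up to a constant, and Theorem 3.4 applies.

(b) Let $\tau=1/(8rW)$. We have $K_\tau^{-1}=I+\frac\tau{1-\tau}(I-\Pi)$, so $\|K_\tau^{-1}-I\|_{\infty\to\infty}\le4\tau$. For a factor of arity $k\in[2,r]$, set $\tilde\psi_f=(K_\tau^{-1})^{\otimes k}\psi_f$. Then

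$$\|\tilde\psi_f-\psi_f\|_\infty\le\big((1+4\tau)^r-1\big)\max\psi_f<\frac{\max\psi_f}W,$$

so $\tilde\psi_f>0$. Create a node with function $\tilde\psi_f$, and join it to its variables by edges with kernel $K_\tau$. Compute an $(\epsilon/r)$-stationary $y$.

In oscillation, the log-message entering node $f$ from $j$ is within $\epsilon/r$ of $\log K_\tau m_{j\to f}$. If these errors were zero, the identity $\psi_f=K_\tau^{\otimes k}\tilde\psi_f$ would give $\Phi_h(y)=\log\mathrm{BP}(m)_{f\to i}$ up to a constant. The $k-1$ errors change $\Phi_h(y)$ by at most $(k-1)\epsilon/r$ in oscillation. Adding the residual of $y_h$ gives at most $\epsilon$. $\square$

For bounded $q$, $W$ and $\Delta$, the total work is $O(N\epsilon^{-2}\log(2/\epsilon))$ arithmetic operations, which is linear in the size of the graph.

### 4.2 Arbitrary factors and hard constraints

In general we insert the channel as a slack block, in the spirit of [23, Section 4.2].

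**Theorem 4.2.** For every model (1), an $\epsilon$-fixed point is found after $O(q^6\Delta^3N\epsilon^{-8}\log(2q/\epsilon))$ node updates. For rational tables, the running time is polynomial in the input size and $1/\epsilon$.

*Proof.* Use the factor graph itself as the network. Put equality functions at the variables, $\psi_f$ at the factors, and $K_{\epsilon/2}$ on every edge. Assumption 2.2 holds with $W=2q/\epsilon$.

Compute an $(\epsilon/2)$-stationary $y$. Let $m_h\propto e^{y_h}$ be the message entering a node through $h$; this defines both kinds of messages in (2). Up to a constant, $\Phi_h(y)=\log K_{\epsilon/2}\mathrm{BP}(m)_h$. Hence $m_h$ is within total variation distance $\epsilon/2$ of $K_{\epsilon/2}\mathrm{BP}(m)_h$, which is within $\epsilon/2$ of $\mathrm{BP}(m)_h$. The bounds follow from Theorem 3.4 and Remark 3.5. $\square$

Here the algorithm accesses a factor only through its BP update. It therefore also runs in polynomial time for parity checks and Boolean clauses of unbounded arity, without forming their tables.

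## 5 The Complexity of High Accuracy

Let BP-FIXED-POINT be the problem of finding an $\epsilon$-fixed point of (1), given rational tables and a rational $\epsilon$ in binary. The class CLS was introduced in [4]. We use three published results.

- **(R1)** $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$ [6].
- **(R2)** Finding an approximate fixed point of a polynomial-time computable self-map of a rational polytope, with Lipschitz constant $2^{\mathrm{poly}}$, is in PPAD [5].
- **(R3)** Given a rational quadratic polynomial $Q$ and $\gamma>0$ in binary, it is CLS-hard to find a $\gamma$-KKT point of $Q$ on $[-1,1]^n$ [7]. This is a point with $\partial_iQ(x)\le\gamma$ whenever $x_i>-1$, and $\partial_iQ(x)\ge-\gamma$ whenever $x_i<1$. We have rescaled the box $[0,1]^n$ used in [7].

**Theorem 5.1.** BP-FIXED-POINT is CLS-complete. It is CLS-hard already for Ising models on simple graphs of maximum degree $8$, with factors $1+J\sigma_i$ and $1+J\sigma_i\sigma_j$ satisfying $|J|\le3/4$.

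Bounded couplings give smooth BP equations, which cannot express a box constraint directly. The first lemma removes the box.

**Lemma 5.2.** The following problem is CLS-hard. The input is a rational $\nu>0$ and a rational quadratic polynomial $R$ in which each variable shares a monomial with at most four others. The task is to find $v$ with $|v_i^3-\partial_iR(v)|\le\nu$ for all $i$.

The cubic term will come from a ferromagnet at the critical point of BP. A *gadget* consists of two spins $A,B$ and three middle spins. Each middle spin is joined to $A$ with $J=2/3$, to $B$ with $J=3/4$, and to nothing else.

Write $m_{f\to i}(\sigma)\propto e^{w_{f\to i}\sigma}$, and put $T_i=\sum_fw_{f\to i}$ and $\mu_i=\tanh T_i$. In this section and in Appendix A.5, $O(\cdot)$ hides absolute constants only. Since $|J|\le3/4$, all entries of $\mathrm{BP}(m)_{f\to i}$ are at least $1/8$. Thus an $\epsilon$-fixed point with $\epsilon\le1/16$ satisfies

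$$w_{f\to i}=\operatorname{artanh}\big(J_f\tanh(T_j-w_{f\to j})\big)+O(\epsilon)\qquad\text{for }f=\{i,j\}, \tag{11}$$

and $w_{f\to i}=\operatorname{artanh}J_f+O(\epsilon)$ for unary $f$.

**Lemma 5.3.** Consider a gadget at such an $\epsilon$-fixed point. Let $g_A$ and $g_B$ be the total fields entering $A$ and $B$ from factors outside the gadget. If $|g_A|,|g_B|,\epsilon\le\Omega\le1$, then

$$\mu_A=O(\Omega^{1/3}),\qquad\mu_B=\mu_A+O(\Omega),\qquad g_A+g_B=\tfrac4{27}\mu_A^3+O(\Omega^{5/3}+\epsilon).$$

*Proof of Theorem 5.1.* **Hardness.** Take an instance $(R,\nu)$ of Lemma 5.2, and create a gadget $(A_i,B_i)$ for each variable. Let $\Gamma\ge1$ bound both the number of monomials of $\frac4{27}R$ and the sum of the absolute values of their coefficients. Choose a rational $t>0$ with $\Gamma t$ below a small absolute constant, and set $\epsilon=t^5$.

For each nonconstant monomial of $\frac4{27}R$, add one *weak* factor:

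| Monomial | Factor |
|---|---|
| $c\,v_i$ | $1+ct^3\sigma_{A_i}$ |
| $c\,v_iv_j$, $i\ne j$ | $1+ct^2\sigma_{A_i}\sigma_{A_j}$ |
| $c\,v_i^2$ | $1+ct^2\sigma_{A_i}\sigma_{B_i}$ |

The graph is simple, and its degrees are at most $3+1+4=8$.

Consider any $\epsilon$-fixed point. Let $\Omega$ be $\epsilon$ plus the maximum, over all spins, of the sum of the absolute values of the incoming weak fields. By (11), $\Omega=O(\Gamma t)$, so $\Omega\le1$.

For a weak factor $f$ at $j\in\{A_i,B_i\}$, Lemma 5.3 gives

$$\tanh(T_j-w_{f\to j})=\mu_{A_i}+O(\Omega)=O(\Omega^{1/3}). \tag{12}$$

Inserting this into (11) yields $\Omega\le O(\Gamma)(t^3+t^2\Omega^{1/3})$. Hence $\Omega=O(\Gamma^3t^3)$.

Put $v_i=\mu_{A_i}/t$, a rational number computable from the messages. Summing the weak fields with (11) and (12), we obtain

$$g_{A_i}+g_{B_i}=\tfrac4{27}t^3\,\partial_iR(v)+O(\Gamma^5t^5).$$

By Lemma 5.3, the left side equals $\frac4{27}t^3v_i^3+O(\Gamma^5t^5)$. Therefore $|v_i^3-\partial_iR(v)|=O(\Gamma^5t^2)$. This is at most $\nu$ for a choice of $t$ of polynomial bit length.

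**Membership in PPAD.** The map $m\mapsto K_{\epsilon/2}\mathrm{BP}(m)$, applied message by message, preserves the polytope of messages with entries at least $\epsilon/(2q)$. It is computable in polynomial time. Its denominators are at least $2^{-\mathrm{poly}}$ there, so it is $2^{\mathrm{poly}}$-Lipschitz. A point that it moves by at most $\epsilon/2$ in total variation is an $\epsilon$-fixed point of BP, and (R2) applies.

**Membership in PLS.** Use the network of Theorem 4.2. Now $W$ may be exponentially large, so we implement Step 3 differently. The ellipsoid method maximizes (5) over the box $\|\alpha\|_\infty,\|\beta\|_\infty\le\lceil\log W\rceil$, which contains a global maximizer, to accuracy $2^{-\mathrm{poly}}$ in polynomial time.

The objective has an $O(1)$-Lipschitz gradient, so its gradient at the computed point is small. This says that the coupling proportional to $u(s)v(t)K(s,t)e^{-\alpha(s)-\beta(t)}$ has marginals $(u',v')$ close to $(u,v)$. The vectors $\log K(ve^{-\beta})$ and $\log K^\top(ue^{-\alpha})$ solve (4) for $(u',v')$, modulo constants. By (9) they approximate the true multipliers. Thus $\lambda$ and $\Psi$ are computable to accuracy $2^{-\mathrm{poly}}$.

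Take the grid points of Remark 3.5 as the solutions of a local search problem. The cost is $\Psi$, computed to within a quarter of the decrease in Lemma 3.2. The neighbor of $y$ is obtained by updating the first active node, if there is one. By Lemma 3.2 a local optimum has no active node. It therefore gives an $\epsilon$-fixed point, as in Theorems 3.4 and 4.2.

By (R1), the problem lies in CLS. $\square$

## 6 Conclusions

Approximate BP fixed points can be computed on every factor graph in time polynomial in the input size and $1/\epsilon$. At exponentially small $\epsilon$ the problem is CLS-complete. Our results do not say that the computed point minimizes the Bethe free energy, or that its beliefs are close to the true marginals.

We have not optimized the exponents of $W$ and $\Delta$, nor the exponent $8$ in Theorem 4.2. It remains open whether a *relative* $\epsilon$-fixed point can be found in time polynomial in the size of the model, $\log W$ and $1/\epsilon$.

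## References

1. G. Birkhoff. Extensions of Jentzsch's theorem. *Trans. Amer. Math. Soc.* 85, 1957.
2. J. Bolte, S. Sabach, M. Teboulle, Y. Vaisbourd. First order methods beyond convexity and Lipschitz gradient continuity with applications to quadratic inverse problems. *SIAM J. Optim.* 28, 2018.
3. V. Chandrasekaran, M. Chertkov, D. Gamarnik, D. Shah, J. Shin. Counting independent sets using the Bethe approximation. *SIAM J. Discrete Math.* 25, 2011.
4. C. Daskalakis, C. Papadimitriou. Continuous local search. *SODA*, 2011.
5. K. Etessami, M. Yannakakis. On the complexity of Nash equilibria and other fixed points. *SIAM J. Comput.* 39, 2010.
6. J. Fearnley, P. Goldberg, A. Hollender, R. Savani. The complexity of gradient descent: CLS = PPAD ∩ PLS. *J. ACM* 70, 2023.
7. J. Fearnley, P. Goldberg, A. Hollender, R. Savani. The complexity of computing KKT solutions of quadratic programs. *STOC*, 2024.
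8. G. D. Forney. Codes on graphs: normal realizations. *IEEE Trans. Inform. Theory* 47, 2001.
9. J. Franklin, J. Lorenz. On the scaling of multidimensional matrices. *Linear Algebra Appl.* 114/115, 1989.
10. T. Heskes, K. Albers, B. Kappen. Approximate inference and constrained optimization. *UAI*, 2003.
11. B. Jiang, T. Lin, S. Ma, S. Zhang. Structured nonconvex and nonsmooth optimization: algorithms and iteration complexity analysis. *Comput. Optim. Appl.* 72, 2019.
12. F. Koehler. Fast convergence of belief propagation to global optima: beyond correlation decay. *NeurIPS*, 2019.
13. G. Luise, S. Salzo, M. Pontil, C. Ciliberto. Sinkhorn barycenters with free support via Frank–Wolfe algorithm. *NeurIPS*, 2019.
14. L. F. Maia, R. D. C. Monteiro, G. N. Silva. A parallel adaptive proximal ADMM for linearly constrained separable composite optimization problems. arXiv:2611.00570, 2026.
15. J. Mooij, H. Kappen. Sufficient conditions for convergence of the sum-product algorithm. *IEEE Trans. Inform. Theory* 53, 2007.
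16. M. Seeger, H. Nickisch. Fast convergent algorithms for expectation propagation approximate Bayesian inference. arXiv:1012.3584, 2010.
17. J. Shin. The complexity of approximating a Bethe equilibrium. *IEEE Trans. Inform. Theory* 60, 2014.
18. Y. W. Teh, M. Welling. The unified propagation and scaling algorithm. *NIPS*, 2001.
19. A. Weller, T. Jebara. Approximating the Bethe partition function. *UAI*, 2014.
20. M. Welling, Y. W. Teh. Belief optimization for binary networks: a stable alternative to loopy belief propagation. *UAI*, 2001.
21. J. Yedidia, W. Freeman, Y. Weiss. Constructing free-energy approximations and generalized belief propagation algorithms. *IEEE Trans. Inform. Theory* 51, 2005.
22. A. Yuille. CCCP algorithms to minimize the Bethe and Kikuchi free energies. *Neural Comput.* 14, 2002.
23. Junyu Zhang, S. Ma, S. Zhang. Primal-dual optimization algorithms over Riemannian manifolds: an iteration complexity analysis. arXiv preprint, October 2017.
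24. Jiawei Zhang, Z.-Q. Luo. A global dual error bound and its application to the analysis of linearly constrained nonconvex optimization. arXiv:2006.16440, 2020.

## A Proofs of the technical lemmas

### A.1 Proof of Lemma 3.1

Let $k(s,t)=K(s,t)e^{-\alpha(s)-\beta(t)}$, and define $k'$ likewise. By (4), $kv=\mathbf 1$ and $k^\top u=\mathbf 1$. Assumption 2.2 gives

$$k(s,t)k(s',t')\le W^2k(s,t')k(s',t).$$

Averaging over $s'\sim u$ and $t'\sim v$ shows that $0<k\le W^2$ entrywise. The same holds for $k'$.

Let $\omega$ be the left side of (9). If $Wd>1/2$, then $\omega\le2\log W\le4W^2d$. So assume $Wd\le1/2$.

We have $\sqrt{(kv')(s)}=\|\sqrt{k(s,\cdot)}\sqrt{v'}\|_2$ and $\|\sqrt{k(s,\cdot)}\sqrt v\|_2=1$. The triangle inequality gives $|\sqrt{(kv')(s)}-1|\le Wd$. Hence

$$\operatorname{osc}(\log kv')\le2\log\frac{1+Wd}{1-Wd}\le5Wd.$$

Now write

$$\alpha'-\alpha=\big[\log K(v'e^{-\beta'})-\log K(v'e^{-\beta})\big]+\log kv'.$$

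Proposition 2.4, together with the symmetric identity for $\beta'-\beta$, gives $\omega\le\kappa\omega+5Wd$. This proves (9).

For (10), use $(\alpha',\beta')$ as a trial point in the maximum (5) defining $G(u,v)$. Since $k'v'=\mathbf 1$ and $k'^\top u'=\mathbf 1$,

$$u^\top k'v=1+X,\qquad X=(u-u')^\top k'(v-v').$$

Using $\log(1+X)\le X$, we get

$$G(u',v')-G(u,v)\le-\langle\alpha',u'-u\rangle-\langle\beta',v'-v\rangle+X.$$

Subtracting $W^2/2$ from every entry of $k'$ leaves $X$ unchanged, so $|X|\le2W^2d^2$ by (3). Replacing $(\alpha',\beta')$ by $(\alpha,\beta)$ costs at most $10W^2d^2$, by (3) and (9). The total is $Ld^2$. $\square$

### A.2 Proof of Lemma 3.2

A superscript $+$ marks values after the iteration. Let $d_h=H(u_h^+,u_h)$, which vanishes unless $h$ belongs to a node of $S$.

Fix $a\in S$. Let $y,u,\lambda,\tilde\lambda$ denote for the moment the vectors stacked over $h\in\partial a$. The exponential form of $p_a^+$ gives

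$$f_a(p_a^+)-f_a(p_a)=\langle y^+,u^+-u\rangle-\mathrm{KL}(p_a\,\|\,p_a^+).$$

Step 1 gives $y^+-\tilde\lambda=-\frac{1-\eta}\eta(y^+-y)$. The inequality $(s-t)\log(s/t)\ge4(\sqrt s-\sqrt t)^2$ gives

$$\langle y^+-y,u^+-u\rangle=\sum_{x:\,\psi_a(x)>0}(p_a^+-p_a)\log\frac{p_a^+}{p_a}\ge4H(p_a^+,p_a)^2\ge\frac4\Delta\sum_{h\in\partial a}d_h^2.$$

Since $4(1-\eta)/(\eta\Delta)\ge3L$, these relations together with (3) and (8) imply

$$f_a(p_a^+)-f_a(p_a)-\langle\lambda,u^+-u\rangle\le\sum_{h\in\partial a}(-3Ld_h^2+\delta d_h).$$

Sum over $a\in S$, and add (10) for every edge, using $d^2\le d_h^2+d_{\bar h}^2$. The multiplier terms cancel, and

$$F^+-F\le\sum_h(-2Ld_h^2+\delta d_h). \tag{13}$$

We turn to the residuals. By (9), $\operatorname{osc}(\lambda_h^+-\lambda_h)\le\frac L2(d_h+d_{\bar h})$ for every $h$. At a node of $S$,

$$y_h^+-\lambda_h=(1-\eta)(y_h-\lambda_h)+\eta(\tilde\lambda_h-\lambda_h),$$

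while $y_h^+=y_h$ elsewhere. Each active node has a half-edge with $\rho_h\ge\epsilon/3-\delta\ge\epsilon/6$. Therefore

$$\sum_h(\rho_h^+-\rho_h)\le-\eta\Big(\frac\epsilon6-\Delta\delta\Big)|S|+L\sum_hd_h. \tag{14}$$

Add $\delta/L$ times (14) to (13). At most $\Delta|S|$ of the $d_h$ are nonzero, and $-2Ld_h^2+2\delta d_h\le\delta^2/(2L)$. Using $\Delta\delta=\eta\epsilon/6$ and $\eta\le1/6$, we conclude that

$$\Psi^+-\Psi\le-|S|\,\frac\delta L\cdot\frac{\eta\epsilon}6\Big(1-\eta-\frac12\Big)\le-|S|\,\frac{\delta\eta\epsilon}{18L}=-\frac{|S|\,\epsilon^2}{108L^3\Delta^3}.\qquad\square$$

### A.3 Proof of Lemma 3.3

At $y=0$ we have $p_a\propto\psi_a$, which minimizes $f_a$. Taking $\alpha=\beta=0$ in (5) gives $G\ge0$, and Jensen's inequality gives $G\le\log W$. Finally, $\rho_h(0)\le\log W$ and $\rho_h(y)\ge0$. Hence

$$\Psi(0)-\Psi(y)\le(1+2\delta/L)\,|E|\log W\le2|E|\log W.\qquad\square$$

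### A.4 Proof of Lemma 5.2

The notation of this proof is independent of Section 3.

**Removing the box.** Take an instance of (R3), scaled so that the absolute values of the coefficients of $Q$ sum to at most $1/2$. Then $\|\nabla Q(x)\|_\infty\le\max\{1,\|x\|_\infty\}$, and $\nabla Q$ is $1$-Lipschitz in the maximum norm. It suffices to find a $4\gamma$-KKT point, where $\gamma=2^{-k}$ and $k\ge2$.

Put $M=2/\gamma$ and $D=4k$. Introduce variables $z_{i,1},\dots,z_{i,D}$, with the conventions $z_{i,0}=x_i$ and $z_{i,D+1}=0$. For $y=(x,z)$, define

$$P(y)=Q(x)+\frac M2\sum_{i=1}^n\sum_{j=1}^{D+1}\big(z_{i,j-1}^2-z_{i,j}\big)^2.$$

If $Y=\|y\|_\infty\ge1$, expanding the squares gives

$$|\partial_lP(y)-2My_l^3|\le4MY^2\quad\text{for every }l. \tag{15}$$

Choose $\nu_0=2^{-O(k)}$ so that $\zeta=7^{D+1}\nu_0$ satisfies $(3M\cdot30^D+1)\zeta\le\gamma/2$. We claim that any $y$ with $\|\nabla P(y)\|_\infty\le\nu_0$ yields a $4\gamma$-KKT point.

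By (15), $\|y\|_\infty\le3$. Fix $i$, drop it from the notation for $z$, and put $\xi_j=M(z_{j-1}^2-z_j)$. Approximate stationarity reads

$$|\partial_iQ(x)+2x_i\xi_1|\le\nu_0,\qquad|\xi_j-2z_j\xi_{j+1}|\le\nu_0\quad(1\le j\le D). \tag{16}$$

*(a) We have $\xi_j\ge-\zeta/7$ for all $j$.* First, $\xi_{D+1}\ge0$. If $z_j<0$, then $\xi_j>0$ by definition. If $z_j\ge0$, then $\xi_j\ge6\min\{\xi_{j+1},0\}-\nu_0$. Backward induction gives $\xi_j\ge-7^D\nu_0$.

*(b) If $|x_i|\le1-\gamma$, then $|\xi_1|\le\gamma$.* If $z_j\ge0$, then $z_j=z_{j-1}^2-\xi_j/M\le z_{j-1}^2+\zeta$. If $z_j<0$, then (a) and (16) give $|z_j|\le\xi_j\le\nu_0+6\zeta/7\le\zeta$. In both cases $|z_j|\le z_{j-1}^2+\zeta$.

Since $|z_j|\le3$, induction gives $|z_j|\le|x_i|^{2^j}+5^j\zeta$. Also, $\xi_{D+1}\le3M|z_D|$ and $|\xi_j|\le6|\xi_{j+1}|+\nu_0$. Hence

$$|\xi_1|\le3M\cdot6^D\big(e^{-8^k}+5^D\zeta\big)+\zeta\le\gamma.$$

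The last step uses $12\cdot5184^k\le e^{8^k}$ for $k\ge2$.

*(c) We have $|x_i|\le1+\gamma$.* Otherwise (16) gives $\xi_1\le2$. Whenever $|z_{j-1}|\ge1+\gamma$ and $\xi_j\le2$, we have $z_j\ge(1+\gamma)^2-\gamma\ge1+\gamma$. For $j\le D$, (16) then gives $\xi_{j+1}\le2$. Induction yields $z_{D+1}\ge1+\gamma$, which is a contradiction.

Replace every $x_i$ with $|x_i|>1-\gamma$ by its sign. By (c), this changes $\nabla Q$ by at most $\gamma$. By (a), (b) and (16), the resulting point is $4\gamma$-KKT. This proves the claim.

**Removing the cubic monomials.** The identity $6s^2t=(t+s)^3+(t-s)^3-2t^3$ lets us write

$$\frac P{2M}=\frac14\sum_ly_l^4+\sum_{j=1}^rc_j\ell_j(y)^3+(\text{quadratic}),$$

where each $\ell_j$ has the form $y_l$ or $y_l\pm y_{l'}$. Let $C=r+\dim y$. Choose a rational $\theta>0$ of polynomial bit length with $216\theta^4\le\nu_0/(4M)$, and set

$$P_\theta=\frac P{2M}+\frac{\theta^4}{4C}\sum_j\ell_j^4.$$

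The gradient of the added term is at most $8\theta^4\|y\|_\infty^3$ in the maximum norm. If $\|\nabla P_\theta(y)\|_\infty\le\nu_0/(4M)$, then (15) again gives $\|y\|_\infty\le3$, and so $\|\nabla P(y)\|_\infty\le\nu_0$. Moreover,

$$CP_\theta=\frac C4\sum_ly_l^4+\frac14\sum_j\big(\theta\ell_j(y)+Cc_j\theta^{-3}\big)^4+(\text{quadratic}). \tag{17}$$

**Separating the variables.** Introduce $C$ copies of each $y_l$, and one variable $w_j$ for each $j$. Call the full vector $v$. Impose the linear constraints that consecutive copies agree and that $w_j=\theta\ell_j+Cc_j\theta^{-3}$. Each constraint on a $w_j$, and each mixed quadratic monomial of (17), is assigned its own copies.

Write the constraints as $Av=b$. Their solutions are $v(y)=v^0+Zy$, where $y$ lists the first copies and $AZ=0$. By (17), $CP_\theta(y)=U(v(y))$ for a function of the form $U(v)=\frac14\sum_iv_i^4+(\text{quadratic})$. Define

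$$U_\Lambda(v)=U(v)+\frac\Lambda2\|Av-b\|^2=\frac14\sum_iv_i^4-R(v).$$

The polynomial $R$ is quadratic, and each variable shares a monomial with at most four others.

Suppose that $\|\nabla U_\Lambda(v)\|_\infty\le\nu\le1$. Taking the inner product with $v-v^0$ gives

$$\langle\nabla U(v),v-v^0\rangle+\Lambda\|Av-b\|^2\le\|v-v^0\|_1.$$

The first term is $\sum_iv_i^4$ plus a polynomial of degree at most three. Hence $\|v\|$ and $\Lambda\|Av-b\|^2$ are bounded by a number $2^{\mathrm{poly}}$ that does not depend on $\Lambda$ or $\nu$.

Let $y$ be the first copies in $v$. Then $\|v-v(y)\|\le2^{\mathrm{poly}}\Lambda^{-1/2}$. We also have $C\nabla P_\theta(y)=Z^\top\nabla U(v(y))$ and $Z^\top\nabla U(v)=Z^\top\nabla U_\Lambda(v)$. It follows that

$$\|\nabla P_\theta(y)\|_\infty\le2^{\mathrm{poly}}\big(\nu+\Lambda^{-1/2}\big).$$

This is at most $\nu_0/(4M)$ for suitable $\Lambda$ and $\nu$ of polynomial bit length. $\square$

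### A.5 Proof of Lemma 5.3

Let $\phi(s)=\operatorname{artanh}(\frac12\tanh s)$. This function is odd and bounded, with $0<\phi'(s)<1/2$ for $s\ne0$. Therefore $\vartheta(s)=s-2\phi(s)$ is odd and positive for $s>0$. Taylor expansion gives $\vartheta(s)=s^3/4+O(|s|^5)$.

Let $a_j$ and $b_j$ be the fields arriving at $B$ and at $A$, respectively, along the $j$-th path. Applying (11) twice, with $\frac23\cdot\frac34=\frac12$, gives

$$a_j=\phi(T_A-b_j)+O(\epsilon),\qquad b_j=\phi(T_B-a_j)+O(\epsilon).$$

Thus $|a_j-a_l|\le\frac12|b_j-b_l|+O(\epsilon)$, and the same holds with $a$ and $b$ exchanged. The three $a_j$ therefore agree up to $O(\epsilon)$, and so do the three $b_j$.

Put $s=T_A-b_1$ and $s'=T_B-a_1$. Then

$$s=g_A+2\phi(s')+O(\epsilon),\qquad s'=g_B+2\phi(s)+O(\epsilon). \tag{18}$$

In particular, $s$ and $s'$ are $O(1)$. Taking absolute values and adding gives $\vartheta(|s|)+\vartheta(|s'|)=O(\Omega)$, so $s,s'=O(\Omega^{1/3})$. The first equation then gives $s-s'=g_A-\vartheta(s')+O(\epsilon)=O(\Omega)$. Consequently,

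$$\mu_A=\tanh(s+b_1)=\tfrac32s+O(\Omega),\qquad\mu_B=\tanh(s'+a_1)=\tfrac32s+O(\Omega).$$

Finally, adding the two equations in (18) yields

$$g_A+g_B=\vartheta(s)+\vartheta(s')+O(\epsilon)=\tfrac12s^3+O(\Omega^{5/3}+\epsilon)=\tfrac4{27}\mu_A^3+O(\Omega^{5/3}+\epsilon).\qquad\square$$
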